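\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\TO}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dist}[1]{\langle #1\rangle}

\begin{document}
\title{Exact generation of random spanning trees in nearly-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to generate an exactly uniform spanning tree of a graph with $n$ vertices and $m$ edges in expected time
\[
O\big(\min\{\,m\log n\,(\log\log n)^{O(1)},\ \ m+n\log^{O(1)}n\,\}\big).
\]
The best earlier bounds were $m^{1+o(1)}$ for exact sampling and $O(m\log^2 m)$ for sampling with a small total variation error. Our bound improves both at every density. It is linear, and hence optimal, once the average degree exceeds a fixed power of $\log n$. We also obtain an exact parallel algorithm with nearly-linear work and polylogarithmic depth.

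The algorithm simulates no random walk. It solves Kirchhoff's equations for a network of periodic nonlinear resistors with random offsets. By the Matrix Tree Theorem, the solution has exactly the distribution of a noisy observation of a random spanning tree, and a few such observations reveal the tree.
\end{abstract}

\section{Introduction}

This paper gives a faster algorithm for drawing a spanning tree of an undirected graph uniformly at random. The problem has been attacked in three main ways.

The first is to count trees with determinants \cite{Gue,Kul}, which leads to an algorithm as fast as matrix multiplication \cite{CMN}. Approximate Gaussian elimination later improved this to $\TO(n^{4/3}m^{1/2}+n^2)$ \cite{DKPRS}.

The second is to read the tree off a random walk, as in the $O(mn)$-time algorithms of Aldous \cite{Ald}, Broder \cite{Bro} and Wilson \cite{Wil}. Kelner and M\k{a}dry \cite{KM} accelerated the walk with Laplacian solvers. In expected time $\TO(m\sqrt n\log 1/\delta)$, they generate a \emph{$\delta$-random} tree, meaning that every tree appears with probability within a factor $1\pm\delta$ of uniform. M\k{a}dry, Straszak and Tarnawski \cite{MST} reached $\TO(m^{4/3})$, and Schild \cite{Sch} obtained an exact algorithm with running time $m^{1+o(1)}$.

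The third is to run a Markov chain on the trees themselves. Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{ALOVV} used it to achieve inverse-polynomial total variation error in time $O(m\log^2m)$. Anari, Liu and Vuong \cite{ALV} showed that, after $\TO(m)$ preprocessing, each such sample costs $\TO(n)$. These samples are not exact, and a small total variation error does not make a tree $\delta$-random.

To our knowledge, the bounds of \cite{Sch} and \cite{ALOVV} are the best known for a single exact and a single approximate sample, respectively (see \cite{HTS} for a recent account). Our main result improves on both.

\begin{theorem}\label{thm:main}
Let $G$ be a connected simple graph with $n$ vertices and $m$ edges. An exactly uniform spanning tree of $G$ can be generated in expected time
\[
O\big(\min\{\,m\log n\,(\log\log n)^{O(1)},\ \ m+n\log^{O(1)}n\,\}\big).
\]
The same bound holds if the edges have positive integer weights of size $n^{O(1)}$ and each tree is to be drawn with probability proportional to the product of its weights.
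\end{theorem}

Time $\Omega(m)$ is necessary, since a bridge hidden at a random position of the edge list has to be found. So Theorem~\ref{thm:main} is optimal when $m\ge n\log^{O(1)}n$. For sparser graphs we do not reach $O(m)$, and that question remains open. The bound we get there matches, up to $\log\log n$ factors, the best known cost of solving one Laplacian system to inverse-polynomial accuracy \cite{JS}.

A simpler version of the algorithm handles arbitrary weights and can be run in parallel.

\begin{theorem}\label{thm:basic}
Let $G$ be a connected multigraph with $m$ edges and arbitrary positive weights. A spanning tree can be drawn with probability exactly proportional to the product of its weights in expected time $O(m\log^{O(1)}m)$, using $O(\log^2m)$ constant-accuracy Laplacian solves. If the weights are polynomially bounded, this can be done in parallel with expected work $O(m\log^{O(1)}m)$ and expected depth $O(\log^{O(1)}m)$.
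\end{theorem}

Samplers of polylogarithmic depth were known \cite{AHSS,AHLVXY}, but with polynomial rather than nearly-linear bounds on their work.

\subsection{Weighted spanning trees and Laplacian solvers}\label{sec:prelim}

Let $G=(V,E)$ be a connected multigraph with weights, or \emph{conductances}, $c_e>0$. Let $\mu_c$ be the distribution on spanning trees with $\mu_c(T)\propto\prod_{e\in T}c_e$. Setting a conductance to zero means deleting the edge. The conductances are \emph{polynomially bounded} if the ratio of any two is $m^{O(1)}$.

We count arithmetic operations on real numbers at unit cost, including square roots, rounding, and drawing a uniform number from $[0,1)$. We do not analyze bit complexity. We assume that $m$ exceeds a large constant, as smaller graphs can be handled by enumeration. An event holds \emph{with high probability} if, for any constant $r$ we choose, its failure probability can be made at most $m^{-r}$ by changing only constant factors in the algorithm.

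Let $A$ be the $E\times V$ matrix whose row $e=(v,v')$ is $\sqrt{c_e}\,(\mathbf 1_v-\mathbf 1_{v'})^\top$. The Laplacian is $L=A^\top A$, and $L_S$ denotes the Laplacian of a subset $S$ of the edges. We write $|\cdot|$ for the Euclidean norm and $\|\varphi\|_L=|A\varphi|$. Let $\K\subseteq\R^E$ be the range of $A$, and let $\Pi=AL^+A^\top$ be the orthogonal projection onto $\K$.

We use the following classical facts (see \cite{LP}). If $A_0$ is $A$ with one column removed, then $\det(A_0^\top A_0)=\sum_T\prod_{e\in T}c_e$; this is the Matrix Tree Theorem. If $R_e$ is the effective resistance between the endpoints of $e$, then
\[
p_e:=\Pr_{T\sim\mu_c}[e\in T]=c_eR_e=\Pi_{ee}=\sum_{e'}\Pi_{ee'}^2 .
\]
In particular $\sum_ep_e=n-1$. Finally, deleting edges cannot decrease an effective resistance.

A \emph{solve with accuracy $\varepsilon$} takes a vector $b\perp\mathbf 1$ and returns a random $\varphi$ with $\Ex\|\varphi-L^+b\|_L^2\le\varepsilon^2\|L^+b\|_L^2$.

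\begin{fact}\label{fa:solver}
A solve with accuracy $\varepsilon\le1/2$ can be performed
\begin{enumerate}
\item in expected time $O(m\log^{O(1)}m\,\log1/\varepsilon)$, for arbitrary conductances \cite{ST,KS};
\item with expected work $O(m\log^{O(1)}m\,\log1/\varepsilon)$ and depth $O(\log^{O(1)}m\,\log1/\varepsilon)$, for polynomially bounded conductances \cite{PS};
\item in expected time $O(m(\log\log n)^{O(1)}\log1/\varepsilon)$, for integer conductances of size $n^{O(1)}$ \cite{JS}.
\end{enumerate}
\end{fact}

The first two solvers are usually stated with a success probability. To put them in the form above, replace an answer $\varphi$ by $0$ whenever $\varphi^\top L\varphi>2b^\top\varphi$, so that it is never worse than $0$, and repeat on the residual.

\subsection{An outline of our approach}

Imagine that a tree $T\sim\mu_c$ has been drawn and hidden from us. Each edge tosses a coin, which comes up heads with probability $3/4$ if the edge is in $T$ and $1/2$ if it is not. Given the coins, $T$ is again a weighted random spanning tree: conductances are multiplied by $3/2$ for heads and by $1/2$ for tails. After $O(\log m)$ such rounds, $T$ is all but determined. So it would suffice to generate the coins with the right joint distribution, without knowing $T$.

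Our main observation is that this is easy. Let $h$ be the triangle wave of period $1$, with $h(0)=0$, that has slope $1/2$ within distance $1/4$ of the integers and slope $-1/2$ elsewhere. Choose $u\in[0,1)^E$ uniformly, and solve
\[
x+\Pi h(x)=u ,
\]
where $h$ acts on each coordinate. Declare that $e$ came up heads if $h$ is increasing at $x_e$. These coins have \emph{exactly} the desired distribution, because the Jacobian determinant of $x\mapsto x+\Pi h(x)$ is a ratio of spanning tree counts. Moreover, $x\mapsto u-\Pi h(x)$ is a contraction, so $O(\log m)$ Laplacian solves approximate $x$ very well. A linear-time test then certifies the coins. This gives Theorem~\ref{thm:basic}.

For Theorem~\ref{thm:main}, we stop after $O(\log\log m)$ rounds. By then all but a small fraction of the edges outside a known tree have small marginals $p_e$. In a dense graph this is true from the start. A second kind of observation then discards most of these edges in one step, and only a small graph is left.

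Several ingredients come from earlier work. Sampling through repeated noisy observations is the idea of stochastic localization \cite{Eld,CE}, which was applied to spanning trees in \cite{AHLVXY}. Baker and Shokrieh \cite{BS} generate a tree from a random point of the quotient by the Laplacian lattice. An, Baker, Kuperberg and Shokrieh \cite{ABKS} prove the Matrix Tree Theorem by tiling a torus with one cell per tree, and Dyer and Frieze \cite{DF} sample bases using a related tiling of a zonotope. Our equation can be seen as a smoothed form of such a tiling, in which locating a point becomes a well-conditioned problem. Obtaining exactness by refining a computation only when a random choice is too close to call follows an observation of Propp about the algorithm of \cite{KM} (see \cite{MST}). Discarding elements of small marginal is used in \cite{Der,ALV}, and a linear-time Laplacian solver for slightly dense graphs appears in \cite{KLP}.

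\subsection{Outline of the paper}

Section~\ref{sec:structure} defines noisy observations and proves the identity that lets us generate them. Section~\ref{sec:algorithm} turns this identity into an algorithm and proves Theorem~\ref{thm:basic}. Section~\ref{sec:improving} speeds up the algorithm and proves Theorem~\ref{thm:main}.

\section{The structure of a noisy observation}\label{sec:structure}

\subsection{Filters}

We will need two kinds of observation, so we define them together. For $t\in\R$, let $\dist t$ be the distance from $t$ to the nearest integer.

\begin{definition}\label{def:filter}
A \emph{filter} is a family of functions $f_e:\R\to[0,m]$, one for each edge, together with a spanning tree $T_0$, called its \emph{backbone}, such that:
\begin{enumerate}
\item $\int_0^1f_e=1$, and for some threshold $w_e$ the function $f_e$ is constant on each of the sets $\{t:\dist t\le w_e\}$ and $\{t:\dist t>w_e\}$;
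\item $f_e\ge1/2$ everywhere for each $e\in T_0$;
\item $L\preceq K L_{T_0}$ for a known number $K=m^{O(1)}$.
\end{enumerate}
The discontinuities of $f_e$ are its \emph{breakpoints}.
\end{definition}

A maximum-weight spanning tree always satisfies the third condition with $K=mn$. Indeed, every edge $e$ closes a path in this tree whose edges have conductance at least $c_e$, so $L_{\{e\}}\preceq nL_{T_0}$ by the Cauchy--Schwarz inequality. If the conductances are polynomially bounded, the same argument shows that every spanning tree satisfies the condition.

To \emph{observe} a tree $T\sim\mu_c$ through a filter, we draw independent points $X_e\in[0,1)$, with density $f_e$ if $e\in T$ and uniformly otherwise. The vector $X$ has density
\[
\rho(x)=\sum_T\mu_c(T)\prod_{e\in T}f_e(x_e).
\]
Bayes' rule gives the following.

\begin{fact}\label{fa:bayes}
Conditioned on $X$, the tree $T$ has distribution $\mu_{c'}$, where $c'_e=c_ef_e(X_e)$. Hence drawing $X$ with density $\rho$, and then a tree from $\mu_{c'}$, produces a tree with distribution $\mu_c$.
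\end{fact}

\subsection{Generating an observation without the tree}

Fix a filter, and put
\[
F_e(t)=\int_0^tf_e,\qquad h_e(t)=F_e(t)-t .
\]
Each $h_e$ is odd and has period $1$. Also $|h_e|\le1/2$, since $F_e$ maps $[0,1/2]$ into itself. We let $F$ and $h$ act on $\R^E$ coordinatewise.

For $u\in\R^E$, define $g_u:\K\to\K$ by
\[
g_u(y)=y-\Pi h(u-y)=\Pi\big(u-F(u-y)\big).
\]
For $y=A\varphi$, the equation $g_u(y)=0$ reads $A^\top(u-F(u-A\varphi))=0$. This is Kirchhoff's current law for the potentials $\varphi$ in a network of nonlinear resistors.

The next lemma is the basis of everything that follows.

\begin{lemma}\label{lem:transport}
For every $u$, the map $g_u$ has a unique zero $y^*$, and $|y^*|\le\sqrt m$. If $u$ is uniform in $[0,1)^E$, then $x^*=u-y^*$, reduced modulo $\Z^E$, has density $\rho$.
\end{lemma}

\begin{proof}
For $y,y'\in\K$ we have
\begin{equation}\label{eq:secant}
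g_u(y)-g_u(y')=\Pi D\,(y-y'),
\end{equation}
where $D$ is diagonal and $D_{ee}$ is the average of $f_e$ between $u_e-y_e$ and $u_e-y'_e$. For any $z=A\varphi\in\K$, Definition~\ref{def:filter} gives
\begin{equation}\label{eq:spectrum}
\frac{|z|^2}{2K}\le\frac12\varphi^\top L_{T_0}\varphi\le z^\top Dz\le m|z|^2 .
\end{equation}
So $\Pi D$ is a symmetric operator on $\K$ with eigenvalues in $[1/(2K),m]$. It follows that $y\mapsto y-g_u(y)/m$ is a contraction of $\K$ with ratio $1-1/(2Km)$. Its unique fixed point is the unique zero $y^*$ of $g_u$. Since $y^*=\Pi h(x^*)$, we have $|y^*|\le\sqrt m$.

Now let $\Phi(x)=x+\Pi h(x)$. The equation $\Phi(x)=u$ holds if and only if $u-x$ lies in $\K$ and is a zero of $g_u$. Thus $\Phi$ is a bijection of $\R^E$, and $x^*=\Phi^{-1}(u)$. Since $h$ is periodic, $\Phi(x+z)=\Phi(x)+z$ for every $z\in\Z^E$. Therefore $\Phi$ induces a bijection of the torus $\R^E/\Z^E$.

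The breakpoints cut $[0,1)^E$ into finitely many boxes. On each box $\Phi$ is affine, with linear part $I+\Pi(D-I)$, where now $D_{ee}=f_e(x_e)$. Write $\Pi=A_0(A_0^\top A_0)^{-1}A_0^\top$. The identity $\det(I+MM')=\det(I+M'M)$ and the Matrix Tree Theorem give
\[
\det\big(I+\Pi(D-I)\big)=\frac{\det(A_0^\top DA_0)}{\det(A_0^\top A_0)}
=\frac{\sum_T\prod_{e\in T}c_ef_e(x_e)}{\sum_T\prod_{e\in T}c_e}=\rho(x).
\]
Hence, for any measurable subset $B$ of the torus, $\Pr[x^*\in B]=\mathrm{vol}\,\Phi(B)=\int_B\rho$.
\end{proof}

\section{Our algorithm}\label{sec:algorithm}

By Fact~\ref{fa:bayes} and Lemma~\ref{lem:transport}, we may draw $u$ uniformly and replace each $c_e$ by $c_ef_e(x_e^*)$, without changing the distribution of the tree that we eventually output. We call this \emph{applying the filter}. We first show how to do it exactly, and then how to use it to find a tree.

\subsection{Applying a filter exactly}

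We need only the values $f_e(x^*_e)$, and not $x^*$ itself. A good approximation to $y^*$ usually determines them, and we can recognize when it does.

\begin{lemma}\label{lem:certify}
Fix a filter and let $u$ be uniform in $[0,1)^E$. Given $u$ and any vector $\varphi\in\R^V$, we can compute all the values $f_e(x_e^*)$ exactly, with probability one. There is a constant $r$, depending only on the exponent in $K=m^{O(1)}$, such that this takes expected time $O(m)$ whenever
\[
\Pr\big[\,|A\varphi-y^*|>m^{-r}\,\big]\le m^{-r}.
\]
The filter may itself be random, provided that it is independent of $u$. In that case the probability and the expectation include its choice.
\end{lemma}

\begin{proof}
For $y\in\K$, let $b=A^\top(u-F(u-y))$, so that $|g_u(y)|^2=b^\top L^+b$. Put $\theta(y)=(b^\top L_{T_0}^+b)^{1/2}$. Its square is the energy of the unique flow on $T_0$ with demands $b$, so it can be computed in time $O(m)$.

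Since $L_{T_0}\preceq L\preceq KL_{T_0}$, we have $|g_u(y)|\le\theta(y)\le\sqrt K|g_u(y)|$. Together with (\ref{eq:secant}) and (\ref{eq:spectrum}), this yields
\begin{equation}\label{eq:cert}
|y-y^*|\le2K\theta(y)\le2K^{3/2}m\,|y-y^*| .
\end{equation}
We \emph{accept} $y$ if, for every $e$, the number $u_e-y_e$ is at distance more than $2K\theta(y)$ from all breakpoints of $f_e$. By (\ref{eq:cert}), an accepted $y$ satisfies $f_e(u_e-y_e)=f_e(x_e^*)$ for all $e$.

Let $\Delta$ be the smallest distance from a coordinate $x_e^*$ to a breakpoint of $f_e$, capped at $1$. By (\ref{eq:cert}), $y$ is accepted whenever $|y-y^*|<\Delta/(3K^{3/2}m)$. By Lemma~\ref{lem:transport}, each $x_e^*$ modulo $1$ has density at most $m$. There are at most two breakpoints per period, so for every filter
\begin{equation}\label{eq:margin}
\Pr[\Delta\le t]\le4m^2t .
\end{equation}

We first test $y=A\varphi$. It is rejected with probability at most $m^{-r}+12K^{3/2}m^{3-r}$. If it is rejected, we compute $\Pi$ by Gaussian elimination and iterate the contraction $y\mapsto y-g_u(y)/m$ from $y=0$ until an iterate is accepted. This takes time $m^{O(1)}\log(2/\Delta)$, with an exponent that does not depend on $r$. By (\ref{eq:margin}), $\Ex\log^2(2/\Delta)=O(\log^2m)$. So, by the Cauchy--Schwarz inequality, the expected cost of this slow branch is $O(1)$ once $r$ is large enough.
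\end{proof}

The output of this procedure is a function of the filter and $u$ alone. Thus, from now on, an unlikely failure in computing $\varphi$ can cost time but cannot affect the distribution of the tree.

We compute $\varphi$ by preconditioned gradient descent.

\begin{lemma}\label{lem:iterate}
Let $L'$ be the Laplacian of a connected graph on $V$, and let $\kappa\ge1$ be a constant. Let $\gamma:\R^V\to\mathbf 1^\perp$ and $\varphi^*\in\R^V$ be such that, for every $\varphi$, we have $\gamma(\varphi)=M(\varphi-\varphi^*)$ for some symmetric matrix $M$ with $\kappa^{-1}L'\preceq M\preceq\kappa L'$. Then, using $O(\log1/\varepsilon)$ evaluations of $\gamma$ and constant-accuracy solves in $L'$, we can find $\varphi$ with $\Ex\|\varphi-\varphi^*\|_{L'}^2\le\varepsilon^2\|\varphi^*\|_{L'}^2$.
\end{lemma}

\begin{proof}
Start from $\varphi=0$. In each step, solve $L'\psi=\gamma(\varphi)$ with accuracy $1/(2\kappa^2)$, and replace $\varphi$ by $\varphi-\psi/\kappa$. An exact solve would multiply $\varphi-\varphi^*$ by $I-\kappa^{-1}L'^+M$, which contracts $\|\cdot\|_{L'}$ by a factor $1-\kappa^{-2}$. Since $\|L'^+\gamma(\varphi)\|_{L'}\le\kappa\|\varphi-\varphi^*\|_{L'}$, the error of the solve adds at most $\|\varphi-\varphi^*\|_{L'}/(2\kappa^2)$ in root mean square. So each step multiplies the root mean square error by at most $1-1/(2\kappa^2)$.
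\end{proof}

\subsection{Polarizing the conductances}

The \emph{polarizing filter} has, for every edge,
\[
f_e(t)=\begin{cases}3/2&\text{if }\dist t\le1/4,\\ 1/2&\text{otherwise.}\end{cases}
\]
Its backbone is a maximum-weight spanning tree. We measure our progress towards a spanning tree $T_1$ by
\[
s(c,T_1)=\Ex_{T\sim\mu_c}|T\setminus T_1|=\sum_{e\notin T_1}p_e .
\]

\begin{lemma}\label{lem:polarize}
For any $N\ge1$, we can compute random conductances $c'$ and a spanning tree $T_1$ such that
\[
\Ex\,\mu_{c'}=\mu_c\qquad\text{and}\qquad\Ex\,s(c',T_1)\le m\exp(-N/32).
\]
This takes $O(N\log m)$ constant-accuracy solves and $O(Nm\log m)$ further expected time. The solves are in copies of $G$ whose conductances have been multiplied by numbers of the form $3^j/2^i$ with $0\le j\le i\le N$.
\end{lemma}

\begin{proof}
We apply the polarizing filter $N$ times, each time to the current conductances and with a fresh $u$.

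Consider one round. Let $\gamma(\varphi)=A^\top(u-F(u-A\varphi))$ and $A\varphi^*=y^*$. As in (\ref{eq:secant}), we have $\gamma(\varphi)=A^\top DA(\varphi-\varphi^*)$ with $\frac12I\preceq D\preceq\frac32I$. So Lemma~\ref{lem:iterate} applies with $L'=L$ and $\kappa=2$. Since $\|\varphi^*\|_L\le\sqrt m$, Markov's inequality shows that $O(\log m)$ steps meet the hypothesis of Lemma~\ref{lem:certify}. This proves the bound on the cost, and Fact~\ref{fa:bayes} gives $\Ex\,\mu_{c'}=\mu_c$.

Let $J$ be the set of edges whose conductance increased in more than $5N/8$ rounds. Let $T_1$ be a spanning tree with as many edges of $J$ as possible, which we find by extending a spanning forest of $J$.

For the analysis, draw a single tree $T\sim\mu_c$ and observe it $N$ times independently. By Fact~\ref{fa:bayes} and induction, the successive conductances in this experiment have the same distribution as in the algorithm, and $T$ has conditional distribution $\mu_{c'}$ at the end. Given $T$, the conductance of an edge increases in each round independently, with probability $3/4$ if the edge is in $T$ and $1/2$ otherwise. Hoeffding's inequality gives $\Ex|T\triangle J|\le m\exp(-N/32)$.

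By the choice of $T_1$, we have $|T_1\triangle J|\le|T\triangle J|$. Hence $2|T\setminus T_1|=|T\triangle T_1|\le2|T\triangle J|$, and taking expectations finishes the proof.
\end{proof}

\subsection{Generating a random spanning tree in expected time $\TO(m)$}

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
Apply Lemma~\ref{lem:polarize} with $N$ a large constant multiple of $\log m$. It remains to sample from $\mu_{c'}$. Write $s=s(c',T_1)$ and $\pi=\mu_{c'}(T_1)$, so that $1-\pi\le s$. Let
\[
\sigma=\sum_{e\notin T_1}\ \sum_{e'\in P(e)}\frac{c'_e}{c'_{e'}},
\]
where $P(e)$ is the path in $T_1$ between the endpoints of $e$. We can compute $\sigma$ in time $O(m\log m)$ using lowest common ancestors.

We need two estimates. First, take Laplacians with respect to $c'$ and delete one row and column. The matrix $M=L_{T_1}^{-1/2}(L-L_{T_1})L_{T_1}^{-1/2}$ is positive semidefinite with trace $\sigma$. So $1/\pi=\det(I+M)\le\exp(\sigma)$, and therefore $\pi\ge1-\sigma$.

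Second, $\sigma\pi$ is the total probability of the trees that differ from $T_1$ by one exchange, so $\sigma\pi\le1-\pi\le s$. Considering the cases $\pi\ge1/2$ and $\pi<1/2$ separately gives $\min\{\sigma,1\}\le2s$.

Now draw $U$ uniformly from $[0,1)$, and output $T_1$ if $U\le1-\sigma$. Otherwise, compute $\pi$ by the Matrix Tree Theorem. Output $T_1$ if $U\le\pi$, and if not, sample from $\mu_{c'}$ conditioned on avoiding $T_1$. This last step takes polynomial time if we decide the edges one by one. Indeed, the total weight of the trees consistent with a set of decisions is given by a determinant, from which we subtract the weight of $T_1$ if it is among them.

The output has distribution exactly $\mu_{c'}$. The slow branch is entered with probability $\Ex\min\{\sigma,1\}\le2m\exp(-N/32)$, so its expected cost is $O(1)$. The first part of Fact~\ref{fa:solver} now gives the sequential bound.

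If $c$ is polynomially bounded, then so are all the conductances that arise, and we can use the parallel solver. The remaining operations are sparse matrix-vector products, spanning tree computations, sums over subtrees and paths, and lowest common ancestors. All have standard parallel implementations with nearly-linear work and polylogarithmic depth. Each slow branch contributes $O(1)$ to the expected work, and hence to the expected depth.
\end{proof}

\section{Obtaining the running time of Theorem \ref{thm:main}}\label{sec:improving}

The algorithm above makes $\Theta(\log m)$ rounds on the whole graph. In this section we show how to finish quickly as soon as we know a tree $T_1$ for which $s(c,T_1)$ is smaller than $m$ by a polylogarithmic factor.

Throughout, the conductances are polynomially bounded, $T_1$ is a given spanning tree, $s=s(c,T_1)$, and $\lambda=\log m$.

\subsection{Graphs that are close to trees}

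\begin{lemma}\label{lem:near}
There is a constant $\beta\ge1$ with the following property. If a weighted graph on $V$ consists of a spanning tree and $k\le m$ further edges, then a solve with accuracy $m^{-O(1)}$, and the exact generation of a random spanning tree, each take expected time $O(n+k\lambda^\beta)$.
\end{lemma}

\begin{proof}
Repeatedly delete loops and vertices of degree one, and replace the two edges at a vertex of degree two, of conductances $c_1$ and $c_2$, by one edge of conductance $c_1c_2/(c_1+c_2)$. This takes time $O(n+k)$ and does not increase the dimension of the cycle space. What remains is a single vertex or has minimum degree at least three, so it has at most $3k$ edges.

For linear systems, these steps are exact Gaussian elimination, and we apply Fact~\ref{fa:solver} to what remains. For trees, we apply Theorem~\ref{thm:basic} and undo the steps. A pendant edge is always in the tree. If a replacement edge is in the tree, we keep both of the edges it replaced. If it is not, we keep exactly one of them, chosen with probability proportional to its conductance. This is correct because keeping both contributes weight $c_1c_2$, while keeping one contributes total weight $c_1+c_2$.
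\end{proof}

We set
\[
q=\lambda^{-\beta-1},\qquad\eta=\frac{q^2}{C\lambda},
\]
where $C$ is a large constant. An edge $e$ is \emph{light} if $p_e\le\eta$.

\subsection{Finding light edges}

Most edges outside $T_1$ are light when $s$ is small. We identify them by measuring resistances in a random subgraph, adapting the uniform sampling argument of Cohen et al.\ \cite{CLMMPS}. We also use the following result of Spielman and Srivastava \cite{SS}.

\begin{fact}\label{fa:embed}
Let $G'$ be a connected subgraph of $G$ on $V$, with effective resistances $R'$. Using $O(\lambda)$ solves in $G'$ with accuracy $m^{-O(1)}$, and $O(\lambda|E(G')|)$ further time, we can compute points $z_v\in\R^d$, with $d=O(\lambda)$, such that with high probability $R'(v,v')\le|z_v-z_{v'}|^2\le2R'(v,v')$ for all $v,v'$.
\end{fact}

\begin{lemma}\label{lem:light}
We can compute a set $Q\subseteq E\setminus T_1$ such that, with high probability, every edge of $Q$ is light, and
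\[
\Ex\,|E\setminus(T_1\cup Q)|=O(qm+s\lambda^{O(1)}).
\]
This can be done in expected time $O(m\lambda)$. If the conductances are integers of size $m^{O(1)}$, it can also be done in expected time $O(m+n\lambda^{O(1)})$.
\end{lemma}

\begin{proof}
Let $S$ contain each edge outside $T_1$ independently with probability $q$, and let $G'=T_1\cup S$ with the original conductances. Let $R'_e$ and $p'_e$ denote resistances and marginals in $G'$. For $e\notin T_1$, put $\tau_e=\min\{1,c_eR'_e\}$. We claim that
\begin{equation}\label{eq:tau}
\Ex\sum_{e\notin T_1}\tau_e\le2s/q .
\end{equation}

Let $R''_e\ge R'_e$ be the resistance between the endpoints of $e$ in $G'-e$. It is independent of whether $e\in S$. If $e\in S$, then $p'_e=c_eR''_e/(1+c_eR''_e)\ge\frac12\min\{1,c_eR''_e\}$. Therefore $\Ex\sum_{e\in S}p'_e\ge\frac q2\,\Ex\sum_{e\notin T_1}\tau_e$. On the other hand, $p'_e\ge p_e$ for every $e\in T_1$, so
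\[
\sum_{e\in S}p'_e=n-1-\sum_{e\in T_1}p'_e\le n-1-\sum_{e\in T_1}p_e=s .
\]
This proves (\ref{eq:tau}).

We compute the points $z_v$ of Fact~\ref{fa:embed}. By Lemma~\ref{lem:near}, this takes expected time $O(\lambda(n+qm\lambda^\beta))=O(m+n\lambda)$. We may assume that the points satisfy their guarantee, as a failure adds only $O(1)$ to the expected counts below. Then an edge $e=(v,v')$ is light whenever
\begin{equation}\label{eq:test}
c_e|z_v-z_{v'}|^2\le\eta ,
\end{equation}
because $p_e=c_eR_e\le c_eR'_e$.

For the first time bound, let $Q$ consist of the edges outside $T_1$ that satisfy (\ref{eq:test}). Testing an edge takes time $O(\lambda)$. An edge that fails the test has $\tau_e\ge\eta/2$, so by (\ref{eq:tau}) the expected number of failures is at most $4s/(q\eta)$.

For the second time bound we need a test that takes constant time. For each of the $O(\lambda)$ integers $j$ in the range of $\lfloor\log_2c_e\rfloor$, partition $\R^d$ by a uniformly shifted grid of cubes with side
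\[
\ell_j=\big(\eta/(2^{j+1}d)\big)^{1/2}.
\]
By sorting, give each vertex an integer label that identifies its cube. This takes time $n\lambda^{O(1)}$ in total. An edge $e=(v,v')\notin T_1$ with $2^j\le c_e<2^{j+1}$ is placed in $Q$ if its endpoints have the same label in grid $j$. Since $c_e$ is a polynomially bounded integer, $j$ can be found by $O(1)$ lookups in a table of size $m$. So this step takes time $O(m)$.

Every edge placed in $Q$ satisfies (\ref{eq:test}). Grid $j$ separates $z_v$ from $z_{v'}$ with probability at most
\[
\min\Big\{1,\frac{\sqrt d\,|z_v-z_{v'}|}{\ell_j}\Big\}\le2d\sqrt{\tau_e/\eta}\le q+\frac{d^2\tau_e}{q\eta}.
\]
Summing over the edges and using (\ref{eq:tau}) completes the proof.
\end{proof}

\subsection{Discarding light edges}

The \emph{window filter} has backbone $T_1$. It has $f_e\equiv1$ for $e\notin Q$, and for $e\in Q$ it has
\[
f_e(t)=\begin{cases}1/q&\text{if }\dist t\le q/2,\\ 0&\text{otherwise.}\end{cases}
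\]
Applying it deletes most of $Q$. It is also cheap to apply. We will see that $y^*$ is very small on light edges, so an edge whose offset $u_e$ is far from the window can be left out of the iteration.

\begin{lemma}\label{lem:window}
Given the set $Q$ of Lemma~\ref{lem:light}, we can generate a tree with distribution exactly $\mu_c$ in expected time $O(m+n\lambda+s\lambda^{O(1)})$.
\end{lemma}

\begin{proof}
We apply the window filter, and then use Lemma~\ref{lem:near} to generate a tree in the resulting graph. By Fact~\ref{fa:bayes}, the output is exact whatever $Q$ is. Only the running time needs proof.

Draw $u$. Call an edge $e\in Q$ \emph{inner} if $\dist{u_e}\le q/4$, and \emph{outer} if $\dist{u_e}>q$. Let $Q'$ be the set of inner edges and $Q''\supseteq Q'$ the set of edges of $Q$ that are not outer. Define
\[
L'=L_{E\setminus Q}+q^{-1}L_{Q'},\qquad L''=L_{E\setminus Q}+q^{-1}L_{Q''}.
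\]
We claim that, with high probability,
\begin{equation}\label{eq:good}
|y_e^*|\le q/4\ \text{ for all }e\in Q,\qquad\text{and}\qquad\tfrac14L\preceq L'\preceq L''\preceq3L .
\end{equation}
In proving this we may fix a set $Q$ whose edges are all light.

For the first assertion, recall that $y^*=\Pi h(x^*)$ and that $h$ is periodic. By Lemma~\ref{lem:transport}, $y^*$ has the same distribution as $\Pi h(X)$, where $X$ is an observation of a tree $T\sim\mu_c$. Given $T$, the variables $h_e(X_e)$ are independent and lie in $[-1/2,1/2]$. They have mean zero, because $h_e$ is odd and $f_e$ is even. Row $e$ of $\Pi$ has squared norm $p_e\le\eta$, so Hoeffding's inequality gives
\[
\Pr[\,|y_e^*|>q/4\,]\le2\exp\big(-q^2/(8\eta)\big)=2\exp(-C\lambda/8).
\]

For the second assertion, note that each edge of $Q$ independently lies in $Q'$ with probability $q/2$ and in $Q''$ with probability $2q$. Thus $\Ex L'\succeq L/2$ and $\Ex L''\preceq2L$. The matrix Bernstein inequality \cite{Tro} states that independent, mean-zero, symmetric $n\times n$ matrices $Y_i$ with $\|Y_i\|\le B$ and $\|\sum_i\Ex Y_i^2\|\le W$ satisfy
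\[
\Pr\Big[\big\|\textstyle\sum_iY_i\big\|\ge t\Big]\le2n\exp\big(-t^2/(2W+2Bt/3)\big).
\]
We apply it with $t=1/4$ to $L^{+/2}(L'-\Ex L')L^{+/2}$, written as a sum over $e\in Q$, and likewise to $L''$. The matrices $L^{+/2}L_{\{e\}}L^{+/2}$ have norm $p_e\le\eta$, and their sum is at most $I$. So we may take $B=\eta/q$ and $W=2\eta/q$. Both are at most $2/(C\lambda)$, and (\ref{eq:good}) follows for large $C$.

Next we simplify the network. For an inner edge, let $\widehat F_e$ be the affine function of slope $1/q$ that agrees with $F_e$ at $u_e$. For an outer edge, let $\widehat F_e$ be the constant $F_e(u_e)$. For all other edges, let $\widehat F_e=F_e$. In every case $\widehat F_e=F_e$ on $[u_e-q/4,\,u_e+q/4]$. Put
\[
\gamma(\varphi)=A^\top\big(u-\widehat F(u-A\varphi)\big).
\]

Suppose that (\ref{eq:good}) holds, and let $A\varphi^*=y^*$. Then $\widehat F(u-y^*)=F(u-y^*)$, so $\gamma(\varphi^*)=0$. The slope of $\widehat F_e$ is $1$ outside $Q$, is $1/q$ on inner edges, is $0$ on outer edges, and lies in $[0,1/q]$ on the rest. Hence $\gamma(\varphi)=M(\varphi-\varphi^*)$ with
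\[
L'\preceq M\preceq L''\preceq12L' .
\]
So Lemma~\ref{lem:iterate} applies with $\kappa=12$. Since $L\preceq4L'$ and $\|\varphi^*\|^2_{L'}\le3m$, a fixed number $O(\lambda)$ of steps gives $|A\varphi-y^*|\le m^{-r}$ with high probability. We run this many steps whether or not (\ref{eq:good}) holds. Lemma~\ref{lem:certify}, applied to the original network, then yields the new conductances in expected time $O(m)$.

To bound the cost of these steps, let $k$ be the number of edges outside $T_1$ that are not outer. By Lemma~\ref{lem:light}, $\Ex k=O(qm+s\lambda^{O(1)})$. The outer edges contribute a fixed vector to $\gamma$, which we compute once in time $O(m)$. After that, evaluating $\gamma$ costs $O(n+k)$, and a solve in $L'$ costs $O(n+k\lambda^\beta)$ by Lemma~\ref{lem:near}. As $q\lambda^{\beta+1}=1$, all the steps together take expected time $O(m+n\lambda+s\lambda^{O(1)})$.

Finally, an edge $e\in Q$ survives the filter with probability $p_e+(1-p_e)q$. So the expected number of surviving edges outside $T_1$ is at most
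\[
\Ex\,|E\setminus(T_1\cup Q)|+s+qm=O(qm+s\lambda^{O(1)}).
\]
By Lemma~\ref{lem:near}, generating a tree in the resulting graph fits within the stated bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Since $G$ is simple and connected, $\lambda=\Theta(\log n)$. We give one algorithm for each of the two bounds, and run the one whose bound is smaller.

For the bound $O(m+n\log^{O(1)}n)$, let $T_1$ be any spanning tree. Then $s\le n$. The second procedure of Lemma~\ref{lem:light}, followed by Lemma~\ref{lem:window}, generates a tree with distribution $\mu_c$ in expected time $O(m+n\lambda^{O(1)})$.

For the other bound, let $\alpha$ be a constant such that the last term in the running time of Lemma~\ref{lem:window} is $O(s\lambda^\alpha)$. Apply Lemma~\ref{lem:polarize} with $N=\lceil32\alpha\ln\lambda\rceil=O(\log\log n)$. After $i$ rounds, the conductances multiplied by $2^i$ are integers of size $n^{O(1)}$, so we can use the third solver of Fact~\ref{fa:solver}. This stage therefore takes expected time $O(m\log n\,(\log\log n)^{O(1)})$. It produces polynomially bounded conductances $c'$ and a tree $T_1$ with $\Ex\,s(c',T_1)\le m\lambda^{-\alpha}$.

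The first procedure of Lemma~\ref{lem:light}, followed by Lemma~\ref{lem:window}, now generates a tree with distribution $\mu_{c'}$ in expected time $O(m\lambda+\lambda^\alpha\,\Ex\,s(c',T_1))=O(m\lambda)$. Since $\Ex\,\mu_{c'}=\mu_c$, this tree has distribution exactly $\mu_c$. \qed

\end{document}
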